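\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{observation}[proposition]{Observation}
\newtheorem{corollary}[proposition]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem*{lemmarec}{Lemma}

\newcommand{\des}{\operatorname{des}}

\begin{document}

\title[On cycle decompositions and perfect path double covers]{On cycle decompositions
of bipartite graphs\\ and perfect path double covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Haj\'os conjectured that $\lfloor (n-1)/2\rfloor$ cycles suffice to decompose any Eulerian
graph on $n$ vertices. We prove that $n-1$ cycles suffice when the graph is bipartite.
Hence every bipartite graph decomposes into at most $2n-2$ cycles and edges, while some
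need $(3/2-o(1))n$. We also obtain the sharp bound $n-1$ for decomposing the symmetric
orientation of a bipartite graph into directed cycles.
Finally, we settle a problem of Fouquet and Vanherpe by showing that every graph of minimum
degree at least two has a compatible perfect path double cover, and we prove the oriented
perfect path double cover conjecture of Maxov\'a and Ne\v{s}et\v{r}il for all bipartite graphs.

\smallskip
\noindent\textbf{Keywords.} Cycle decomposition, Haj\'os' conjecture, bipartite graphs,
perfect path double covers.
\end{abstract}
\maketitle

\section{Introduction}

To \emph{decompose} a graph is to write it as a union of edge-disjoint subgraphs.
Our graphs are finite and simple, and we call a graph \emph{Eulerian} if all its degrees are
even, whether or not it is connected. These are exactly the graphs that decompose into cycles,
and a classical question is: \emph{how many cycles does an Eulerian graph on $n$ vertices need?}
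Haj\'os (see~\cite{Lovasz}) conjectured that $\lfloor (n-1)/2\rfloor$ always suffice.
This would be tight even for bipartite graphs, as $K_{2,n-2}$ shows for even $n$.
The conjecture is open. It is known for graphs of maximum degree at most four~\cite{FK}
and for planar and projective-planar graphs~\cite{FX,Seyffarth}, and it holds asymptotically
for graphs of linear minimum degree~\cite{GGKO}.
Here we consider bipartite graphs, with no assumption on their degrees.
We do not reach the conjectured bound, but we come within a factor of two of it.

\begin{theorem}\label{theo:euler}
Every Eulerian bipartite graph on $n$ vertices decomposes into at most $n-1$ cycles.
\end{theorem}

A weaker conjecture, due to Erd\H{o}s and Gallai (see~\cite{EGP}), states that every graph
decomposes into $O(n)$ cycles and edges. Conlon, Fox and Sudakov~\cite{CFS} proved the bound
$O(n\log\log n)$, and Buci\'c and Montgomery~\cite{BM} improved it to $O(n\log^* n)$.
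A recent preprint of OpenAI~\cite{OpenAI} proves the conjecture, with a bound stated as $Cn$
for an absolute constant $C$. The best constant is unknown. Erd\H{o}s~\cite{Erdos} observed
that it is at least $3/2$, and complete bipartite graphs already show this (see~\cite{BM}).
We are not aware of an earlier upper bound with a small explicit constant for bipartite graphs.
Theorem~\ref{theo:euler} places the best constant for this class between $3/2$ and~$2$.

\begin{theorem}\label{theo:eg}
Every bipartite graph on $n$ vertices decomposes into at most $n-1$ cycles and at most
$n-1$ edges.
\end{theorem}

When each edge is to be used twice, our argument is sharp.
The \emph{symmetric orientation} $G_s$ of a graph $G$ is the digraph with the two arcs $uv$
and $vu$ for each edge $uv$ of $G$. Directed cycles of length two are allowed in the next
statement, and every tree attains its bound.

\begin{theorem}\label{theo:sym}
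If $G$ is a bipartite graph on $n$ vertices, then $G_s$ decomposes into at most $n-1$
directed cycles.
\end{theorem}

Double covers by paths give rise to related problems. Let $G$ have no isolated vertices.
A \emph{perfect path double cover} of $G$ is a family of paths of positive length such that
each edge lies in exactly two members and each vertex is an end of exactly two members.
Bondy~\cite{Bondy} conjectured that such a family always exists, and Li~\cite{Li} proved it.
Fouquet and Vanherpe~\cite{FV} call the cover \emph{compatible} if, for each vertex $v$, the two
paths that end at $v$ do so with different edges. They proved that minimally
$2$-edge-connected graphs have compatible covers, and posed the problem of extending this to all
$2$-edge-connected graphs. We settle their problem, and no connectivity is needed.

\begin{theorem}\label{theo:cppdc}
A graph without isolated vertices has a compatible perfect path double cover if and only if its
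minimum degree is at least two.
\end{theorem}

An \emph{oriented perfect path double cover} of $G$ is a decomposition of $G_s$ into directed
paths such that exactly one path starts, and exactly one ends, at each vertex.
Maxov\'a and Ne\v{s}et\v{r}il~\cite{MN2} conjectured that every connected graph other than
$K_3$ and $K_5$ has one. The known cases include graphs with all degrees odd, unions of two
trees~\cite{MN1}, and complete bipartite graphs~\cite{BO}. We prove the whole bipartite case.
The general conjecture remains open.

\begin{theorem}\label{theo:oppdc}
Every bipartite graph without isolated vertices has an oriented perfect path double cover.
\end{theorem}

In all the proofs we order the vertices and let each walk leave a vertex towards a neighbour
close to the one it came from. This idea goes back to Perles, who used it to find long zigzag
paths in convex geometric graphs; see F\"uredi, Jiang, Kostochka, Mubayi and
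Verstra\"ete~\cite{FJKMV}. The paths in Theorem~\ref{theo:cppdc} are his zigzags.
The new ingredient for cycles is Lemma~\ref{lem:count}, which bounds the number of cycles into
which a closed trail splits.

\subsection{Organization of the paper}
Theorems~\ref{theo:euler}--\ref{theo:sym} are proved in two stages.
In Section~\ref{sec:trails} we define the descents of a closed trail and find decompositions
into closed trails with at most $n$ descents in total.
In Section~\ref{sec:cycles} we split each of these trails into fewer cycles than it has descents.
Theorems~\ref{theo:cppdc} and~\ref{theo:oppdc} are proved in Section~\ref{sec:paths},
apart from a lemma on zigzags, whose proof is given in Section~\ref{sec:zigzag}.

\section{Decomposing into closed trails with few descents}\label{sec:trails}

From now on, the vertex set of each graph or digraph under consideration is $\{1,\ldots,n\}$,
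and vertices are compared as integers. Digraphs have no loops or parallel arcs, but they may
have opposite arcs. A \emph{closed trail} of a digraph is a cyclic sequence
$W=v_0v_1\cdots v_{\ell-1}$, with $\ell\geq 2$ and indices in $\mathbb{Z}_\ell$, such that the
pairs $v_iv_{i+1}$ are distinct arcs. It is a \emph{directed cycle} if its vertices are distinct.

\begin{definition}[descents]\label{def:descent}
Let $W=v_0v_1\cdots v_{\ell-1}$ be a closed trail. An index $i\in\mathbb{Z}_\ell$ is a
\emph{descent} of $W$ if $v_{i+1}\leq v_{i-1}$. We say that this descent is \emph{at} the
vertex $v_i$, and we write $\des(W)$ for the number of descents of $W$.
\end{definition}

Thus a descent compares the two neighbours of $v_i$ on the trail, and the value of $v_i$ plays
no role. The descents of a decomposition into closed trails are those of all its members.
This section is devoted to the next theorem, which does not require $G$ to be bipartite.

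\begin{theorem}\label{theo:trails}
Let $G$ be a graph.
\begin{itemize}
\item[\emph{(i)}] If $G$ is Eulerian, then some orientation of $G$ has a decomposition into
closed trails with at most one descent at each vertex.
\item[\emph{(ii)}] The digraph $G_s$ has a decomposition into closed trails with exactly one
descent at each non-isolated vertex.
\end{itemize}
\end{theorem}

\subsection{Two tools}
A \emph{transition system} of a digraph $D$ assigns to each vertex $v$ a bijection $\tau_v$
from its in-neighbours to its out-neighbours. The map that sends the arc $uv$ to the arc from
$v$ to $\tau_v(u)$ is then a permutation of the arcs of $D$, and each of its orbits is a closed
trail. This gives our first tool.

\begin{observation}\label{obs:transitions}
A transition system of $D$ determines a decomposition of $D$ into closed trails. The number of
descents of this decomposition at $v$ is the number of in-neighbours $u$ of $v$ with
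$\tau_v(u)\leq u$.
\end{observation}

The second tool is an orientation in which in-neighbours and out-neighbours are evenly
interleaved. It comes from the standard pairing argument that bounds the discrepancy of two
permutations (see~\cite{Spencer}).

\begin{lemma}\label{lem:orientation}
Every Eulerian graph has an orientation with the following property. If a vertex $v$ has
neighbours $u_1<u_2<\cdots<u_{2k}$, then for each $j\in\{1,\ldots,k\}$ exactly one of
$u_{2j-1}$ and $u_{2j}$ is an in-neighbour of $v$.
\end{lemma}

\begin{proof}
Split each vertex $v$ of degree $2k$ into $k$ vertices, the $j$th of which receives the edges
$vu_{2j-1}$ and $vu_{2j}$. The resulting graph is $2$-regular. Orient each of its components as
a directed cycle, and give each original edge the direction that it has there.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:trails}}
For (i), orient $G$ as in Lemma~\ref{lem:orientation}. Let $v$ have neighbours
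$u_1<\cdots<u_{2k}$, where $k\geq 1$. In the pair $\{u_{2j-1},u_{2j}\}$, let $a_j$ be the
in-neighbour of $v$ and $b_j$ the out-neighbour. Set
\[
\tau_v(a_j)=b_{j+1}\quad\text{for } 1\leq j<k,\qquad\text{and}\qquad \tau_v(a_k)=b_1 .
\]
This defines a transition system. For $j<k$ we have $a_j\leq u_{2j}<u_{2j+1}\leq b_{j+1}$.
So only $a_k$ can contribute a descent at $v$, and (i) follows from
Observation~\ref{obs:transitions}.

For (ii), let $v$ have neighbours $u_1<\cdots<u_d$, where $d\geq 1$. In $G_s$, each of them is
both an in-neighbour and an out-neighbour of $v$. Set $\tau_v(u_j)=u_{j+1}$ for $1\leq j<d$,
and $\tau_v(u_d)=u_1$. Then $\tau_v(u)\leq u$ holds exactly for $u=u_d$, and we apply
Observation~\ref{obs:transitions} again. \qed

\section{Closed trails into cycles}\label{sec:cycles}

We now split closed trails at repeated vertices until only cycles remain. In a bipartite graph
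each cycle has at least two descents, whereas each split creates at most one. The number of
descents at the start therefore limits the number of splits.
We call a digraph \emph{bipartite} if its underlying graph is bipartite.

\begin{lemma}\label{lem:two}
Every closed trail of a bipartite digraph has at least two descents.
\end{lemma}

\begin{proof}
Let $W=v_0\cdots v_{\ell-1}$ be the trail. Since $\ell$ is even, the indices in
$\mathbb{Z}_\ell$ have a well-defined parity. Among the even indices, choose $i$ with $v_i$
maximum. Then $v_{i+2}\leq v_i$, so the odd index $i+1$ is a descent.
(If $\ell=2$, then $v_{i+2}=v_i$, and the conclusion still holds.)
The same choice among the odd indices gives an even descent.
\end{proof}

\begin{lemma}\label{lem:split}
If a closed trail $W$ is not a directed cycle, then it decomposes into two closed trails $W_1$
and $W_2$ such that $\des(W_1)+\des(W_2)\leq\des(W)+1$.
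\end{lemma}

\begin{proof}
After a cyclic shift of the indices, we may write $W=v_0\cdots v_{\ell-1}$ with $v_0=v_j=v$ for
some $j\neq 0$. There are no loops, so $2\leq j\leq \ell-2$. The closed trails
\[
W_1=v_0v_1\cdots v_{j-1}\qquad\text{and}\qquad W_2=v_jv_{j+1}\cdots v_{\ell-1}
\]
decompose $W$. Each term other than $v_0$ and $v_j$ keeps its predecessor and its successor, so
it gives a descent after the split if and only if it gave one before.

Put $a=v_{\ell-1}$, $b=v_1$, $c=v_{j-1}$ and $d=v_{j+1}$. The split replaces the two passages
$avb$ and $cvd$ of $W$ by the passage $cvb$ of $W_1$ and the passage $avd$ of $W_2$.
The number of descents can grow by two only if neither old passage is a descent and both new
ones are. In that case
\[
a<b\leq c<d\leq a,
\]
which is impossible.
\end{proof}

\begin{lemma}\label{lem:count}
Every closed trail $W$ of a bipartite digraph decomposes into at most $\des(W)-1$ directed cycles.
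\end{lemma}

\begin{proof}
We use induction on the length of $W$. If $W$ is a directed cycle, then $1\leq \des(W)-1$ by
Lemma~\ref{lem:two}. Otherwise, take $W_1$ and $W_2$ from Lemma~\ref{lem:split}.
Both are shorter closed trails of the same bipartite digraph. By induction, $W$ decomposes into
at most
\[
(\des(W_1)-1)+(\des(W_2)-1)\leq \des(W)-1
\]
directed cycles.
\end{proof}

\begin{proof}[\emph{\textbf{Proof of Theorems~\ref{theo:euler} and~\ref{theo:sym}}}]
Let $G$ be a bipartite graph on $n$ vertices. We may assume that it has an edge.
For Theorem~\ref{theo:euler}, let $D$ be the orientation of $G$ given by
Theorem~\ref{theo:trails}(i). For Theorem~\ref{theo:sym}, let $D=G_s$.
In both cases, Theorem~\ref{theo:trails} decomposes $D$ into closed trails $W_1,\ldots,W_t$,
where $t\geq 1$, with at most $n$ descents in total. By Lemma~\ref{lem:count}, $D$ decomposes
into at most
\[
\sum_{i=1}^{t}\bigl(\des(W_i)-1\bigr)\leq n-t\leq n-1
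\]
directed cycles. This proves Theorem~\ref{theo:sym}. An orientation of a simple graph has no
directed cycle of length two. So in the first case the directed cycles are cycles of $G$, and
Theorem~\ref{theo:euler} follows.
\end{proof}

\begin{proof}[\emph{\textbf{Proof of Theorem~\ref{theo:eg}}}]
Delete the edges of one cycle of $G$ at a time until a forest $F$ remains. Then $F$ has at most
$n-1$ edges. The graph $G-E(F)$ is Eulerian and bipartite, so by Theorem~\ref{theo:euler} it has
a decomposition into at most $n-1$ cycles.
\end{proof}

We used that the graph is bipartite only in Lemma~\ref{lem:two}, and there it is needed: the
directed triangle $3\,2\,1$ has a single descent. Theorem~\ref{theo:sym} itself fails for $K_4$,
whose symmetric orientation has no decomposition into three directed Hamilton cycles.
Still, Theorem~\ref{theo:eg} gives explicit bounds for all graphs of bounded chromatic number.

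\begin{corollary}
Let $G$ be a graph on $n$ vertices with chromatic number at most $2^r$, where $r$ is a positive
integer. Then $G$ decomposes into at most $2r(n-1)$ cycles and edges. If $G$ is Eulerian, then
it decomposes into at most $4r(n-1)/3$ cycles.
\end{corollary}

\begin{proof}
Colour $G$ properly with the elements of $\{0,1\}^r$, and assign each edge to the first
coordinate in which the colours of its ends differ. This decomposes $G$ into $r$ bipartite
graphs. By Theorem~\ref{theo:eg}, $G$ decomposes into at most $r(n-1)$ cycles and at most
$r(n-1)$ edges. If $G$ is Eulerian, then these single edges form an Eulerian graph, which
decomposes into at most $r(n-1)/3$ cycles.
\end{proof}

\section{Perfect path double covers}\label{sec:paths}

To obtain paths in place of cycles, we cut the closed trails at their descents.

\begin{proof}[\emph{\textbf{Proof of Theorem~\ref{theo:oppdc}}}]
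Decompose $G_s$ into closed trails as in Theorem~\ref{theo:trails}(ii). Each of them has at
least two descents, by Lemma~\ref{lem:two}. Cutting the trails at all their descents decomposes
$G_s$ into directed walks of positive length. There is exactly one descent at each vertex, so
exactly one of these walks starts there and exactly one ends there.

Let $w_0w_1\cdots w_m$ be one of the walks. None of its internal terms is a descent, so
\[
w_0<w_2<w_4<\cdots\qquad\text{and}\qquad w_1<w_3<w_5<\cdots .
\]
These two sequences lie on different sides of the bipartition. Hence $w_0,\ldots,w_m$ are
distinct, and the walk is a directed path.
\end{proof}

In an arbitrary graph, two increasing sequences as above may share a vertex. Zigzags avoid
this, because their two sequences approach each other along a circle. Place the vertices
$1,\ldots,n$ clockwise on a circle. For distinct vertices $a$ and $b$, let $I(a,b)$ be the set of
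vertices that lie strictly between $a$ and $b$ on the clockwise arc from $a$ to $b$.

\begin{definition}[zigzags]\label{def:zigzag}
Let $v_0v_1\cdots v_\ell$ be a walk in a graph, with $\ell\geq 1$, whose steps are labelled
alternately $+$ and $-$, starting with either sign. For $1\leq i\leq \ell$, put
\[
A_i=\begin{cases}
I(v_{i-1},v_i) & \text{if the step from $v_{i-1}$ to $v_i$ has label $+$},\\
I(v_i,v_{i-1}) & \text{if the step from $v_{i-1}$ to $v_i$ has label $-$}.
\end{cases}
\]
The walk is a \emph{zigzag} if $v_{i+1}\in A_i$ for all $1\leq i<\ell$.
\end{definition}

The next fact underlies the argument of Perles (see~\cite{FJKMV}). For completeness, we prove it
in Section~\ref{sec:zigzag}.

\begin{lemma}\label{lem:zigzag}
Every zigzag is a path.
\end{lemma}

\begin{proof}[\emph{\textbf{Proof of Theorem~\ref{theo:cppdc}}}]
Two paths that end at a vertex of degree one use the same edge there, so the degree condition is
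necessary. Conversely, let $G$ have minimum degree at least two.

We build an auxiliary multigraph $H$. Replace each edge $e$ of $G$ by two copies $e^+$ and $e^-$,
labelled $+$ and $-$. Let $v$ be a vertex, and let $u_1,\ldots,u_d$ be its neighbours in the
order in which they are met going clockwise from $v$. Split $v$ into $d+1$ vertices
$v^0,\ldots,v^d$, and for $1\leq j\leq d$ attach
\[
(vu_j)^-\ \text{ to }\ v^{j-1}\qquad\text{and}\qquad (vu_j)^+\ \text{ to }\ v^{j}.
\]
Doing this at every vertex gives $H$. The vertices $v^0$ and $v^d$ have degree one.
For $0<j<d$, the vertex $v^j$ has degree two, and its edges are $(vu_j)^+$ and $(vu_{j+1})^-$.
Thus each component of $H$ is a path or a cycle.

Consider a walk of positive length in $H$ that never uses the same edge twice in succession.
We claim that its projection to $G$ is a zigzag. The labels alternate, because the two edges at
a vertex of degree two have different labels. Let $v^j$ be an internal vertex of the walk.
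If the walk enters $v^j$ by the edge with label $+$, then the projection passes through
$u_j,v,u_{j+1}$ in this order, and $u_{j+1}\in I(u_j,v)$.
If it enters by the edge with label $-$, then the projection passes through $u_{j+1},v,u_j$, and
$u_j\in I(v,u_{j+1})$. These are the conditions of Definition~\ref{def:zigzag}, so the claim holds.

Going twice around a cycle of $H$ would give a zigzag with a repeated vertex, contrary to
Lemma~\ref{lem:zigzag}. So all components of $H$ are paths. By the same lemma, their projections
form a family $\mathcal{P}$ of paths of $G$, one for each component.

A path does not repeat an edge, so $e^+$ and $e^-$ lie in different components of $H$.
Hence each edge $e$ of $G$ lies in exactly two members of $\mathcal{P}$.
Likewise, a path does not repeat a vertex, so $v^0$ and $v^d$ lie in different components.
Hence $v$ is an end of exactly two members of $\mathcal{P}$. Their edges at $v$ are $vu_1$ and
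$vu_d$, which differ because $d\geq 2$. Therefore $\mathcal{P}$ is a compatible perfect path
double cover of $G$.
\end{proof}

The assumption $d\geq 2$ was used only for compatibility, so the construction also gives a direct
proof of Li's theorem~\cite{Li}.

\section{Proof of Lemma~\ref{lem:zigzag}}\label{sec:zigzag}

We keep the notation of Definition~\ref{def:zigzag} and restate the lemma.

\begin{lemmarec}[Lemma~\ref{lem:zigzag}]
Every zigzag is a path.
\end{lemmarec}

\begin{proof}
Let $v_0\cdots v_\ell$ be a zigzag, and let $1\leq i<\ell$. If the $i$th step has label $+$, then
$v_{i+1}\in I(v_{i-1},v_i)$ and the next step has label $-$, so
\[
A_{i+1}=I(v_{i+1},v_i)\subseteq I(v_{i-1},v_i)=A_i .
\]
If the $i$th step has label $-$, then $v_{i+1}\in I(v_i,v_{i-1})$ and the next step has label
$+$, so
\[
A_{i+1}=I(v_i,v_{i+1})\subseteq I(v_i,v_{i-1})=A_i .
\]
Thus $A_1\supseteq A_2\supseteq\cdots\supseteq A_\ell$.

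Now let $0\leq i<j\leq \ell$. If $j=i+1$, then $v_i$ and $v_j$ are adjacent, and hence distinct.
If $j\geq i+2$, then $v_j\in A_{j-1}\subseteq A_{i+1}$, whereas $v_i\notin A_{i+1}$ by definition.
So no vertex is repeated.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BO}
B.~Bagheri Gh. and B.~Omoomi,
\emph{On the oriented perfect path double cover conjecture},
arXiv:1207.1961.

\bibitem{Bondy}
J.~A. Bondy,
\emph{Perfect path double covers of graphs},
J. Graph Theory \textbf{14} (1990), 259--272.

\bibitem{BM}
M.~Buci\'c and R.~Montgomery,
\emph{Towards the Erd\H{o}s--Gallai cycle decomposition conjecture},
Adv. Math. \textbf{437} (2024), 109434.

\bibitem{CFS}
D.~Conlon, J.~Fox and B.~Sudakov,
\emph{Cycle packing},
Random Structures Algorithms \textbf{45} (2014), 608--626.

\bibitem{Erdos}
P.~Erd\H{o}s,
\emph{On some of my conjectures in number theory and combinatorics},
Congr. Numer. \textbf{39} (1983), 3--19.

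\bibitem{EGP}
P.~Erd\H{o}s, A.~W. Goodman and L.~P\'osa,
\emph{The representation of a graph by set intersections},
Canad. J. Math. \textbf{18} (1966), 106--112.

\bibitem{FX}
G.~Fan and B.~Xu,
\emph{Haj\'os' conjecture and projective graphs},
Discrete Math. \textbf{252} (2002), 91--101.

\bibitem{FK}
O.~Favaron and M.~Kouider,
\emph{Path partitions and cycle partitions of Eulerian graphs of maximum degree~$4$},
Studia Sci. Math. Hungar. \textbf{23} (1988), 237--244.

\bibitem{FV}
J.-L. Fouquet and J.-M. Vanherpe,
\emph{On normal partitions in cubic graphs},
arXiv:0809.4822.

\bibitem{FJKMV}
Z.~F\"uredi, T.~Jiang, A.~Kostochka, D.~Mubayi and J.~Verstra\"ete,
\emph{Tight paths in convex geometric hypergraphs},
Advances in Combinatorics 2020:1, arXiv:2002.09457.

\bibitem{GGKO}
A.~Gir\~ao, B.~Granet, D.~K\"uhn and D.~Osthus,
\emph{Path and cycle decompositions of dense graphs},
J. London Math. Soc. \textbf{104} (2021), 1085--1134.

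\bibitem{Li}
H.~Li,
\emph{Perfect path double covers in every simple graph},
J. Graph Theory \textbf{14} (1990), 645--650.

\bibitem{Lovasz}
L.~Lov\'asz,
\emph{On covering of graphs},
in: Theory of Graphs (Proc. Colloq., Tihany, 1966), Academic Press, 1968, 231--236.

\bibitem{MN1}
J.~Maxov\'a and J.~Ne\v{s}et\v{r}il,
\emph{On oriented path double covers},
Discrete Math. \textbf{233} (2001), 371--380.

\bibitem{MN2}
J.~Maxov\'a and J.~Ne\v{s}et\v{r}il,
\emph{On covers of graphs},
Discrete Math. \textbf{276} (2004), 287--294.

\bibitem{OpenAI}
OpenAI,
\emph{A linear cycle-and-edge decomposition of every graph},
preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Seyffarth}
K.~Seyffarth,
\emph{Haj\'os' conjecture and small cycle double covers of planar graphs},
Discrete Math. \textbf{101} (1992), 291--306.

\bibitem{Spencer}
J.~Spencer,
\emph{Ten Lectures on the Probabilistic Method},
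2nd ed., SIAM, 1994.

\end{thebibliography}

\end{document}
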